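\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Haus}{\mathscr{H}}
\newcommand{\Tg}{\mathcal{N}}
\newcommand{\BMO}{\mathrm{BMO}}
\newcommand{\Lay}{\mathfrak{L}}

\title{On stationary polyharmonic maps, width fields\\ and partial regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\paragraph*{Abstract}
We prove that a stationary polyharmonic map of any order $m$, from a domain of any dimension $n>2m$ into a sphere or an equivariantly embedded compact homogeneous space, is smooth outside a closed $\Haus^{n-2m}$-null set. The known cases rest on monotonicity formulas, which are not available for general $m$. We use none. Instead we adapt the towers and width functions in A.~Merlo's proof of the WALA conjecture to show that a stationary map, with any target, has little energy where its energy density is large.

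\tableofcontents

\section{Introduction}

A weakly harmonic map into a sphere can be discontinuous at every point \cite{Riviere}. This behaviour disappears when the map is also critical under deformations of its domain. L.~C.~Evans proved that such maps, called stationary, are smooth outside a closed $\Haus^{n-2}$-null set \cite{Evans}, and F.~Bethuel extended the theorem to all closed targets \cite{Bethuel}. In both proofs stationarity enters through the monotonicity formula \cite{Price}, which passes smallness of the scaled energy from one ball to the smaller balls inside it.

The same problem arises for the energies
$$
\int_\Omega|\nabla^m u|^2,\qquad u:\Omega\subseteq\R^n\to\Tg\subseteq\R^d,
$$
whose critical points are the extrinsic polyharmonic maps. In the critical dimension $n=2m$ these maps are smooth, by the work of A.~Gastel and C.~Scheven \cite{GS}; see also \cite{GSZ} for spheres. For $n>2m$ singularities do occur, and one expects the singular set of a stationary map to be $\Haus^{n-2m}$-null. For $m=2$ and spherical targets this was proved by S.-Y.~A.~Chang, L.~Wang and P.~Yang, who found a monotonicity formula for the purpose \cite{CWY}; see also \cite{Angelsberg}. General targets were treated by C.~Wang and M.~Struwe \cite{Wang,Struwe}.

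For $m\geq3$ the radial variation of the energy contains terms with no evident sign, and only special cases have been settled. S.~Blatt obtained a monotonicity formula for $m=3$ in a bounded range of dimensions \cite{Blatt}. G.~Angelsberg and D.~Pumberger proved regularity under smallness and higher integrability assumptions \cite{AP}. A.~Gastel proved partial regularity for minimizers when the first $2m-1$ homotopy groups of the target vanish \cite{Gastel}. To our knowledge the problem has remained open for stationary maps into spheres of general order.

\subsection*{The partial regularity problem and main results}

Throughout the paper $m\geq1$, $n>2m$, and
$$k:=n-2m.$$
A map $u\in W^{m,2}(\Omega;\R^d)$ is \emph{stationary} if
$$
\frac{d}{dt}\Big|_{t=0}\int_\Omega\big|\nabla^m\big(u\circ(\mathrm{id}+tX)\big)\big|^2=0
\qquad\text{for every }X\in C_c^\infty(\Omega;\R^n).
$$
A monotonicity formula would bound the $k$-dimensional density ratios of the energy at every point. Our first result bounds them outside a set of small energy. It involves neither the target nor the Euler--Lagrange equation.

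\begin{theorem}\label{thm:nonconc}
Let $v\in W^{m,2}(B_2;\R^d)$ be stationary and let $E:=\sum_{j=1}^m\int_{B_2}|\nabla^jv|^2$. For $\lambda\geq2$ set
$$
U_\lambda:=\Big\{x\in B_1:\int_{B(x,r)\cap B_2}|\nabla^mv|^2>\lambda E\,r^k\text{ for some }r>0\Big\}.
$$
Then
$$\int_{U_\lambda}|\nabla^mv|^2\leq\frac{C(n,m)}{\log\lambda}\,E.$$
\end{theorem}

We call $\Tg\subseteq\R^d$ a \emph{homogeneous target} if it is an orbit of a closed subgroup of $O(d)$. Spheres, orthogonal groups, and Stiefel and Grassmann manifolds are examples, and every compact Riemannian homogeneous space has an isometric embedding of this kind \cite{Moore}. A map $u\in W^{m,2}(\Omega;\Tg)$ is \emph{weakly polyharmonic} if
\begin{equation}\label{eq:EL}
\int_\Omega\langle\nabla^mu,\nabla^m\psi\rangle=0
\end{equation}
for every compactly supported $\psi\in W^{m,2}\cap L^\infty(\Omega;\R^d)$ with $\psi(x)\in T_{u(x)}\Tg$ almost everywhere. It is \emph{stationary polyharmonic} if it is also stationary.

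\begin{theorem}\label{thm:main}
Let $\Tg$ be a homogeneous target, let $\Omega\subseteq\R^n$ be open, and let $u\in W^{m,2}(\Omega;\Tg)$ be stationary polyharmonic. Then $u$ is smooth outside a relatively closed set $\Sigma\subseteq\Omega$ with $\Haus^{n-2m}(\Sigma)=0$.

Moreover, there is $\varepsilon_0=\varepsilon_0(n,m,\Tg)>0$ such that $u$ is smooth in $B(x,r/2)$ whenever $B(x,r)\subseteq\Omega$ and
$$\sum_{j=1}^mr^{2j-n}\int_{B(x,r)}|\nabla^ju|^2\leq\varepsilon_0.$$
\end{theorem}

Thus the theorems of Evans and of Chang, Wang and Yang hold for every order and in every dimension. Minimizers are stationary polyharmonic, so for homogeneous targets Theorem~\ref{thm:main} also removes the topological assumption in \cite{Gastel}. In particular it covers minimizers into spheres of dimension less than $2m$.

\subsection*{Towers and width fields}

The scheme behind Theorem~\ref{thm:nonconc} comes from A.~Merlo's proof of the WALA conjecture \cite{Merlo}. There, a failure of the desired estimate produces a tower of $N$ layers of cubes, all carrying the same mass. The layers are thin, and so they admit width functions in the sense of G.~Alberti, M.~Cs\"ornyei and D.~Preiss \cite{ACP,AM}. These are functions of small amplitude whose derivative in a given direction is nonnegative everywhere and of order one on the layer. Merlo uses them to build a single function that registers all $N$ layers and has Lipschitz constant independent of $N$. The analytic hypothesis, applied to that one function, bounds $N$.

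We follow this scheme with stationarity as the analytic hypothesis. Directional derivatives are replaced by the pairing of the stress tensor with the gradient of a vector field. A \emph{width field} is a field for which this pairing is nonnegative everywhere and controls the energy on the layer. Since the energy is rotation invariant, we can build width fields explicitly from the radial field of the classical monotonicity formula, and we do not need the joining of cones or the large gaps between scales used in \cite{Merlo}.

The new difficulty is that a Lipschitz bound does not suffice, because the first variation contains derivatives of the field up to order $m$. For the same reason the problem is not of the type treated in \cite{DGPR}, where bounds on thin sets are proved for measures satisfying a first-order equation. We show that the higher derivatives of the field of the whole tower act boundedly on the relevant Sobolev spaces, with a norm independent of $N$. The terms with no sign are therefore paid for once, whereas the positive term is gained $N$ times.

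\subsection*{Structure of the proof}

Given a compact set $K\subseteq U_\lambda$, we stop at the scales where the density ratio equals $2E,4E,\dots,2^NE$, with $N=\lfloor\log_2\lambda\rfloor$. This gives $N$ layers of balls, and the triples of each layer cover $K$. The densities grow geometrically, so the whole tower obeys the same $k$-dimensional counting bound as a single layer. A trace inequality turns that bound into the required control of the width field, and stationarity gives $N\int_K|\nabla^mv|^2\leq CE$.

For Theorem~\ref{thm:main} we use the blow-up argument of \cite{Evans,CWY}, together with F.~H\'elein's conservation laws \cite{Helein}. One has to prove strong convergence of normalized maps with vanishing energy. In \cite{Evans,CWY} monotonicity makes these maps bounded in $\BMO$. Theorem~\ref{thm:nonconc} gives less: they are bounded in $\BMO$ up to an arbitrarily small error in energy. We arrange the argument so that this error is only ever multiplied by bounded functions.

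\subsection*{Further developments}

We do not prove Theorem~\ref{thm:main} for arbitrary closed targets. Theorem~\ref{thm:nonconc} applies to them, but our compactness argument needs the conservation laws of Lemma~\ref{lem:target}.

\subsection*{Organization of the paper}

Section~\ref{sec:prel} collects the identities satisfied by stationary polyharmonic maps and the tools from harmonic analysis. Section~\ref{sec:nonconc} constructs width fields and towers and proves Theorem~\ref{thm:nonconc}. Section~\ref{sec:reg} contains the compactness argument and the proof of Theorem~\ref{thm:main}.

\section{Preliminaries}\label{sec:prel}

\subsection{Notation}

\begin{center}
\begin{tabular}{cp{0.72\textwidth}}
$B(x,r)$, $B_r$ & open balls with centres $x$ and $0$\\
$x_B$, $r_B$, $3B$ & centre, radius and concentric triple of the ball $B$\\
$d_B(x)$ & the number $r_B+|x-x_B|$; thus $B\subseteq B(x,R)$ if and only if $d_B(x)\leq R$\\
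$\nabla^ju$ & the tensor of all derivatives of order $j$\\
$a\star b$ & a bilinear expression in $a,b$ with constant coefficients\\
$P_R$ & Littlewood--Paley projection to frequencies $|\xi|\sim1/R$, for $R\in2^\Z$\\
$[g]$ & the Morrey norm $\sup_{x,r}\big(r^{-k}\int_{B(x,r)}|g|^2\big)^{1/2}$
\end{tabular}
\end{center}

Constants $C$ and $c$ depend only on $n$, $m$ and, when there is one, the target. We use the Gagliardo--Nirenberg inequality in the following form: a bounded $W^{m,2}$ map satisfies $\nabla^ju\in L^{2m/j}_{\mathrm{loc}}$ for $1\leq j\leq m$.

\subsection{The stress tensor}

\begin{definition}
For $v\in W^{m,2}(\Omega;\R^d)$ let $G_{ab}:=\langle\nabla^{m-1}\partial_av,\nabla^{m-1}\partial_bv\rangle$. The \emph{stress tensor} of $v$ is
$$S:=|\nabla^mv|^2\,I-2m\,G.$$
\end{definition}

The matrix $G$ is positive semidefinite with trace $|\nabla^mv|^2$. Hence $\operatorname{tr}S=k|\nabla^mv|^2$.

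\begin{lemma}\label{lem:stress}
If $v$ is stationary, then for every $X\in C_c^\infty(\Omega;\R^n)$
$$
\Big|\int S:\nabla X\Big|\leq C\sum_{s=1}^{m-1}\int|\nabla^mv|\,|\nabla^{m-s}v|\,|\nabla^{s+1}X|.
$$
\end{lemma}

\begin{proof}
Let $\Phi_t:=\mathrm{id}+tX$. By the chain rule, $\partial_{a_1\dots a_m}(v\circ\Phi_t)$ equals
$$
\partial_{a_1\dots a_m}v+t\sum_{l=1}^m\sum_{b=1}^n\partial_{a_l}X^b\,\partial_{a_1\dots a_{l-1}b\,a_{l+1}\dots a_m}v
+t\sum_{s=1}^{m-1}\nabla^{s+1}X\star\nabla^{m-s}v
$$
up to an error $O(t^2)\sum_{j=1}^m|\nabla^jv|$, where the derivatives of $v$ are evaluated at $\Phi_t(x)$. We square, change variables by $y=\Phi_t(x)$, and differentiate at $t=0$. This gives
$$
0=\int\big(2m\,G:\nabla X-|\nabla^mv|^2\operatorname{div}X\big)+\sum_{s=1}^{m-1}\int\langle\nabla^mv,\nabla^{s+1}X\star\nabla^{m-s}v\rangle,
$$
and the lemma follows.
\end{proof}

\subsection{Homogeneous targets}

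Let $\Tg$ be an orbit of a closed subgroup of $O(d)$, and let $A_1,\dots,A_L$ be antisymmetric matrices spanning its Lie algebra. For $y\in\Tg$ the vectors $A_ly$ span $T_y\Tg$. Let $T(y)$ be the orthogonal projection onto $T_y\Tg$. The linear map $(c_l)\mapsto\sum_lc_lA_ly$ has constant rank on $\Tg$, so its pseudoinverse is smooth in $y$. Hence there are $Y_l\in C_c^\infty(\R^d;\R^d)$ with
\begin{equation}\label{eq:frame}
T(y)\xi=\sum_{l=1}^L\langle Y_l(y),\xi\rangle A_ly\qquad\text{for }y\in\Tg,\ \xi\in\R^d.
\end{equation}
This representation is due to H\'elein \cite{Helein}.

\begin{lemma}\label{lem:target}
Let $u\in W^{m,2}(\Omega;\Tg)$. Then, almost everywhere,
\begin{equation}\label{eq:normal}
|(I-T(u))\nabla^mu|\leq C\sum_{j=1}^{m-1}|\nabla^ju|^{m/j}.
\end{equation}
Suppose also that $u$ is weakly polyharmonic. Let $B\Subset\Omega$ be a ball, and let $\varphi\in W^{m,2}(B)$ have compact support and satisfy $\nabla^j\varphi\in L^{2m/j}$ for $1\leq j\leq m$. Then for every $l$, with all norms taken over $B$,
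\begin{equation}\label{eq:conservation}
\Big|\int\langle\nabla^mu,\nabla^m\varphi\otimes A_lu\rangle\Big|
\leq C\|\nabla^mu\|_2\sum_{j=1}^{m-1}\|\nabla^j\varphi\|_{\frac{2m}{j}}\|\nabla^{m-j}u\|_{\frac{2m}{m-j}}.
\end{equation}
\end{lemma}

\begin{proof}
Differentiate the identity $(I-T(u))\nabla u=0$ a further $m-1$ times. It follows that $|(I-T(u))\nabla^mu|$ is bounded by a sum of products $C|\nabla^{j_1}u|\cdots|\nabla^{j_p}u|$ with $j_1+\dots+j_p=m$ and $1\leq j_i\leq m-1$. Young's inequality gives \eqref{eq:normal}.

By mollification it suffices to prove \eqref{eq:conservation} for smooth $\varphi$. Take $\psi=\varphi A_lu$ in \eqref{eq:EL} and expand
$$
\nabla^m\psi=\nabla^m\varphi\otimes A_lu+\sum_{j=1}^{m-1}\nabla^j\varphi\star\nabla^{m-j}u+\varphi A_l\nabla^mu.
$$
The last term is pointwise orthogonal to $\nabla^mu$, because $A_l$ is antisymmetric. H\"older's inequality bounds the contribution of the sum.
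\end{proof}

The passage from continuity to smoothness is known.

\begin{theorem}[{\cite{GS}}]\label{thm:GS}
A H\"older continuous, weakly extrinsic polyharmonic map of order $m$ from a domain in $\R^n$, $n\geq2m$, into a smooth closed submanifold of $\R^d$ is smooth.
\end{theorem}

For $m=1$ this is the classical statement for harmonic maps.

\subsection{Gradients of order $m$ and BMO}

Let $\dot H^m:=\{w\in L^{2n/k}(\R^n):\nabla^mw\in L^2\}$. Let $\Pi$ be the orthogonal projection of $L^2(\R^n;(\R^n)^{\otimes m})$ onto $\nabla^m\dot H^m$, and let $J:L^2\to\dot H^m$ be defined by $\nabla^mJ=\Pi$. Both are Fourier multipliers, with symbols that are smooth away from the origin and homogeneous of degrees $0$ and $-m$ respectively. In particular $J$ is the convolution with a kernel that is smooth away from the origin and homogeneous of degree $m-n$. By the Sobolev and Rellich theorems, $J$ is bounded from $L^2$ to $L^{2n/k}$ and compact from $L^2$ to $W^{m-1,2}(B_1)$. On $\R^d$-valued tensors these operators act componentwise.

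The next lemma is standard, see \cite{Adams,Strzelecki}. We include its short proof.

\begin{lemma}\label{lem:BMO}
For $g\in L^2$, $w\in\dot H^m\cap\BMO$ and $1\leq j\leq m-1$,
\begin{align}
\|Jg\|_{\BMO}&\leq C[g],\label{eq:adams}\\
\|\nabla^jw\|_{2m/j}^{m/j}&\leq C\|w\|_{\BMO}^{m/j-1}\|\nabla^mw\|_2.\label{eq:GN}
\end{align}
\end{lemma}

\begin{proof}
Fix a ball $B$ of radius $r$. By the Sobolev inequality, the mean of $|J(g\mathbf 1_{3B})|$ over $B$ is at most $Cr^{-k/2}\|g\|_{L^2(3B)}\leq C[g]$. Next, $\int_{B(x_B,R)}|g|\leq C[g]R^{n-m}$ for every $R$. Summing over dyadic annuli, we find $|\nabla J(g\mathbf 1_{\R^n\setminus3B})|\leq C[g]/r$ on $B$. This proves \eqref{eq:adams}.

Let $M$ be the Hardy--Littlewood maximal operator. We have
$$|P_R\nabla^jw|\leq C\min\big\{R^{-j}\|w\|_{\BMO},\,R^{m-j}M(\nabla^mw)\big\}.$$
Summing over $R$ gives $|\nabla^jw|\leq C\|w\|_{\BMO}^{1-j/m}M(\nabla^mw)^{j/m}$, and \eqref{eq:GN} follows.
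\end{proof}

We also need to know that multiplication by a function of small energy almost preserves gradients.

\begin{lemma}\label{lem:product}
Let $y\in W^{m,2}\cap L^\infty(\R^n)$ have compact support and let $w\in\dot H^m\cap\BMO$. Then
$$
\|(I-\Pi)(y\nabla^mw)\|_2\leq C\big(\|w\|_{\BMO}+\|\nabla^mw\|_2\big)\sum_{j=1}^m\|\nabla^jy\|_{2m/j}.
$$
\end{lemma}

\begin{proof}
After mollifying $w$ we may assume that $w$ and all its derivatives are bounded. Since $\Pi$ fixes $\nabla^m(yw)$ and $\nabla^my$, the Leibniz rule gives
$$
(I-\Pi)(y\nabla^mw)=\Pi(w\nabla^my)-w\,\Pi\nabla^my-(I-\Pi)\sum_{j=1}^{m-1}\nabla^jy\star\nabla^{m-j}w.
$$
The commutator theorem of R.~Coifman, R.~Rochberg and G.~Weiss \cite{CRW} states that $\|\Pi(wh)-w\Pi h\|_2\leq C\|w\|_{\BMO}\|h\|_2$, and this bounds the first two terms. The sum is bounded by H\"older's inequality and \eqref{eq:GN}.
\end{proof}

\section{Non-concentration results}\label{sec:nonconc}

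In this section we prove Theorem~\ref{thm:nonconc}. We first attach a width field to a finite family of balls. We then show that, for a thin family, the error terms it produces in Lemma~\ref{lem:stress} are bounded by the energy. This yields a packing estimate, which we apply to a tower. Families of balls may contain repetitions, and sums count them with multiplicity.

\subsection{Width fields}

\begin{definition}
Let $W(x):=x\,(1+|x|^2)^{-k/2}$. The \emph{width field} of a finite family of balls $\Lay$ is
$$
Z_\Lay(x):=\sum_{B\in\Lay}r_B\,W\Big(\frac{x-x_B}{r_B}\Big).
$$
For an integer $s\geq-1$ we also set
$$\omega_s(x):=\sum_{B\in\Lay}\frac{r_B^k}{d_B(x)^{k+s}}.$$
\end{definition}

\begin{proposition}\label{prop:width}
Let $S$ be the stress tensor of a map $v$. Then
\begin{enumerate}
\item $S:\nabla Z_\Lay\geq c\,|\nabla^mv|^2\sum_{B\in\Lay}\mathbf 1_{3B}$ almost everywhere;
\item $|\nabla^{s+1}Z_\Lay|\leq C\omega_s$ for $-1\leq s\leq m-1$.
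\end{enumerate}
\end{proposition}

\begin{proof}
Write $\langle z\rangle:=(1+|z|^2)^{1/2}$, so that $\nabla W(z)=\langle z\rangle^{-k}I-k\langle z\rangle^{-k-2}z\otimes z$. Since $\operatorname{tr}S=k|\nabla^mv|^2$, for every $z\in\R^n$ we have
\begin{align*}
S:\nabla W(z)&=k\langle z\rangle^{-k}|\nabla^mv|^2-k\langle z\rangle^{-k-2}\big(|z|^2|\nabla^mv|^2-2m\langle Gz,z\rangle\big)\\
&=k\langle z\rangle^{-k-2}\big(|\nabla^mv|^2+2m\langle Gz,z\rangle\big).
\end{align*}
This is nonnegative, and it is at least $c|\nabla^mv|^2$ when $|z|<3$. Taking $z=(x-x_B)/r_B$ and summing over $B$ proves item 1. Item 2 follows by scaling from $|\nabla^{s+1}W(z)|\leq C\langle z\rangle^{-k-s}$.
\end{proof}

\subsection{Thin families}

\begin{definition}
A finite family of balls $\Lay$ is \emph{thin} if
$$
\sum_{B\in\Lay,\ B\subseteq B(y,R)}r_B^k\leq2^{k+1}R^k\qquad\text{for every }y\in\R^n\text{ and }R>0.
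$$
\end{definition}

A thin family behaves like a set of codimension $2m$. Hardy's inequality of order $s$ should therefore hold around it when $s<m$, and these are exactly the orders that occur in Lemma~\ref{lem:stress}. The following trace inequality, of Fefferman--Phong type \cite{Fefferman}, makes this precise.

\begin{proposition}\label{prop:hardy}
If $\Lay$ is thin and $1\leq s\leq m-1$, then
$$\|\omega_sf\|_2\leq C\|\nabla^sf\|_2\qquad\text{for every }f\in W^{s,2}(\R^n).$$
\end{proposition}

\begin{proof}
For $t\in2^\Z$ let
$$\theta_t(x):=t^{-k}\sum_{B\in\Lay,\ d_B(x)\leq t}r_B^k.$$
Thinness gives $\theta_t\leq2^{k+1}$.

\medskip
\textbf{Step I. Reduction to single scales.}
Grouping the balls according to the size of $d_B(x)$, we get $\omega_s\leq C\sum_tt^{-s}\theta_t$. Therefore
\begin{equation}\label{eq:square}
\omega_s^2\leq C\sum_tt^{-s}\theta_t\sum_{\tau\geq t}\tau^{-s}\theta_\tau\leq C\sum_tt^{-2s}\theta_t.
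\end{equation}

\textbf{Step II. Averages of $\theta_t$.}
Let $R\geq t$. For each $B$, the set $\{x:d_B(x)\leq t\}$ has measure at most $Ct^n$, and it meets $B(y,R)$ only if $B\subseteq B(y,2R)$. Hence
$$
\int_{B(y,R)}\theta_t\leq Ct^{n-k}\sum_{B\subseteq B(y,2R)}r_B^k\leq C\Big(\frac tR\Big)^{2m}R^n.
$$
Choose a Schwartz function $\phi$ with $P_Rf=\phi_R*P_Rf$, where $\phi_R:=R^{-n}\phi(\cdot/R)$, and take it to be even. Summing the last estimate over dyadic annuli, and using $\theta_t\leq C$ when $R<t$, we obtain
$$\big\||\phi_R|*\theta_t\big\|_\infty\leq C\min\{1,(t/R)^{2m}\}\qquad\text{for all }t,R.$$
By the Cauchy--Schwarz inequality $|P_Rf|^2\leq C|\phi_R|*|P_Rf|^2$. Thus
\begin{equation}\label{eq:onescale}
\|\theta_t^{1/2}P_Rf\|_2\leq C\min\{1,(t/R)^m\}\,\|P_Rf\|_2.
\end{equation}

\textbf{Step III. Summation.}
Let $a_R:=R^{-s}\|P_Rf\|_2$, so that $\sum_Ra_R^2\leq C\|\nabla^sf\|_2^2$. By \eqref{eq:onescale},
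$$
t^{-s}\|\theta_t^{1/2}f\|_2\leq C\sum_R\min\big\{(R/t)^s,(t/R)^{m-s}\big\}\,a_R.
$$
Since $0<s<m$, the right-hand side is a convolution on $2^\Z$ with a summable kernel. Young's inequality gives $\sum_tt^{-2s}\int\theta_t|f|^2\leq C\|\nabla^sf\|_2^2$, and \eqref{eq:square} completes the proof.
\end{proof}

\subsection{A packing estimate}

\begin{proposition}\label{prop:packing}
Let $v$ and $E$ be as in Theorem~\ref{thm:nonconc}. Let $\Lay$ be a thin family of balls with centres in $B_1$ and radii at most $1$. Then
$$\sum_{B\in\Lay}\int_{3B\cap B_1}|\nabla^mv|^2\leq CE.$$
\end{proposition}

\begin{proof}
Fix $\chi\in C_c^\infty(B_2)$ with $0\leq\chi\leq1$ and $\chi=1$ on $B_{3/2}$, and let $X:=\chi Z_\Lay$. All the balls lie in $B_2$, so $\sum_Br_B^k\leq C$. Outside $B_{3/2}$ we have $d_B\geq1/2$ for every $B$. Since $k\geq1$, the functions $\omega_{-1},\dots,\omega_{m-1}$ are bounded by $C$ there. Item 2 of Proposition~\ref{prop:width} then gives
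$$
|\nabla X-\chi\nabla Z_\Lay|\leq C,\qquad|\nabla^{s+1}X|\leq C(\chi\,\omega_s+1)\quad\text{for }1\leq s\leq m-1.
$$
By Lemma~\ref{lem:stress} and Proposition~\ref{prop:hardy},
\begin{align*}
\int\chi\,S:\nabla Z_\Lay
&\leq CE+CE^{1/2}\sum_{s=1}^{m-1}\|\omega_s\,\chi\nabla^{m-s}v\|_2\\
&\leq CE+CE^{1/2}\sum_{s=1}^{m-1}\|\nabla^s(\chi\nabla^{m-s}v)\|_2\leq CE.
\end{align*}
Item 1 of Proposition~\ref{prop:width} bounds the left-hand side from below by a constant times the sum in the statement.
\end{proof}

\subsection{Towers}

\begin{proposition}\label{prop:tower}
Let $\mu$ be an absolutely continuous measure on $\R^n$ of total mass at most $1$, and let $N\geq1$ be an integer. Let $K$ be a compact set such that every $x\in K$ satisfies $\mu(B(x,r))>2^Nr^k$ for some $r>0$. Then there are finite families $\Lay_1,\dots,\Lay_N$ of balls, with centres in $K$ and radii at most $1$, such that
\begin{enumerate}
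\item $K\subseteq\bigcup_{B\in\Lay_i}3B$ for every $i$;
\item the union of $\Lay_1,\dots,\Lay_N$, counted with multiplicity, is thin.
\end{enumerate}
\end{proposition}

\begin{proof}
For $x\in K$ and $1\leq i\leq N$ let
$$\rho_i(x):=\sup\{r>0:\mu(B(x,r))>2^ir^k\}\in(0,1].$$
The function $r\mapsto\mu(B(x,r))$ is continuous. Hence
\begin{equation}\label{eq:stopping}
\mu(B(x,r))\leq2^ir^k\quad\text{for }r\geq\rho_i(x),\qquad\text{with equality at }r=\rho_i(x).
\end{equation}
Finitely many of the balls $B(x,\rho_i(x))$ cover $K$. Vitali's lemma selects from them a pairwise disjoint family $\Lay_i$ satisfying item 1.

Fix $B(y,R)$. We may assume that it contains a ball of some layer. Let $i_0$ be the smallest index of such a layer, and let $B'\in\Lay_{i_0}$ be contained in $B(y,R)$. Then $B(y,R)\subseteq B(x_{B'},2R)$ and $2R\geq r_{B'}$, so \eqref{eq:stopping} gives $\mu(B(y,R))\leq2^{i_0}(2R)^k$. For $i\geq i_0$, disjointness and the equality in \eqref{eq:stopping} give
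$$
\sum_{B\in\Lay_i,\ B\subseteq B(y,R)}r_B^k=2^{-i}\sum_{B\in\Lay_i,\ B\subseteq B(y,R)}\mu(B)\leq2^{i_0-i}(2R)^k.
$$
Summing over $i\geq i_0$ proves item 2.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nonconc}]
Multiples of stationary maps are stationary, so we may assume that $E=1$. Let $\mu$ be the measure with density $|\nabla^mv|^2\mathbf 1_{B_2}$, let $N:=\lfloor\log_2\lambda\rfloor$, and let $K$ be a compact subset of the open set $U_\lambda$. Apply Proposition~\ref{prop:packing} to the tower of Proposition~\ref{prop:tower}. Since the triples of each layer cover $K$,
$$
N\mu(K)\leq\sum_{i=1}^N\sum_{B\in\Lay_i}\mu(3B\cap B_1)\leq C.
$$
We conclude by taking the supremum over $K$.
\end{proof}

\section{Regularity results}\label{sec:reg}

From now on $\Tg$ is a homogeneous target. We first restate Theorem~\ref{thm:nonconc} as a splitting property of sequences. We then use the splitting to prove strong convergence of blow-ups, and deduce energy decay and Theorem~\ref{thm:main}.

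\subsection{Diffuse sequences}

\begin{definition}
A bounded sequence $(g_i)$ in $L^2(\R^n)$ is \emph{diffuse} if for every $\gamma\in(0,1)$ one can write $g_i=g_i'+g_i''$ with
$$
\sup_i\,[g_i']<\infty\qquad\text{and}\qquad\|g_i''\|_2\leq\gamma\quad\text{for all large }i.
$$
We call this a \emph{$\gamma$-splitting}. The bound on $[g_i']$ may depend on $\gamma$.
\end{definition}

\begin{remark}\label{rem:diffuse}
Diffuse sequences are closed under sums and under multiplication by uniformly bounded functions. Every strongly convergent sequence is diffuse, since bounded functions with compact support have finite Morrey norm and are dense in $L^2$. Finally, for a $\gamma$-splitting of tensors of order $m$, the functions $Jg_i'$ are bounded in $\dot H^m\cap\BMO$ for large $i$, by \eqref{eq:adams}.
\end{remark}

\begin{lemma}\label{lem:diffuse}
Let $v_i\in W^{m,2}(B_2;\R^d)$ be stationary, with $\sum_{j=1}^m\int_{B_2}|\nabla^jv_i|^2=1$. Then $(\mathbf 1_{B_1}\nabla^mv_i)$ is diffuse.
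\end{lemma}

\begin{proof}
Let $U_\lambda^i$ be the set of Theorem~\ref{thm:nonconc} for $v_i$. Put $g_i'':=\mathbf 1_{U_\lambda^i}\nabla^mv_i$ and $g_i':=\mathbf 1_{B_1\setminus U_\lambda^i}\nabla^mv_i$. For $\lambda$ large depending on $\gamma$ we have $\|g_i''\|_2\leq\gamma$. A ball of radius $r$ containing a point $x\in B_1\setminus U_\lambda^i$ lies in $B(x,2r)$, so $[g_i']^2\leq2^k\lambda$.
\end{proof}

\subsection{The compactness lemma}

\begin{lemma}\label{lem:compact}
Let $u_i\in W^{m,2}(B_2;\Tg)$ be stationary polyharmonic, and suppose that
$$0<\varepsilon_i:=\Big(\sum_{j=1}^m\int_{B_2}|\nabla^ju_i|^2\Big)^{1/2}\to0.$$
Let $\bar u_i$ be the mean of $u_i$ over $B_2$ and let $v_i:=(u_i-\bar u_i)/\varepsilon_i$. Then a subsequence of $(v_i)$ converges strongly in $W^{m,2}(B_{1/4})$ to a map $v$ with $\|v\|_{W^{m,2}(B_2)}\leq C$ and $\Delta^mv=0$ in $B_{1/2}$.
\end{lemma}

\begin{proof}
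We divide the proof into six steps. All constants $C$ are independent of the parameter $\gamma$ of the splittings.

\medskip
\textbf{Step I. The setup.}
By the Poincar\'e inequality $\|v_i\|_{W^{m,2}(B_2)}\leq C$. After passing to a subsequence, $v_i\to v$ weakly in $W^{m,2}(B_2)$ and strongly in $W^{m-1,2}(B_2)$, and $u_i$ converges almost everywhere to a constant $p\in\Tg$.

Fix cutoffs $\chi\in C_c^\infty(B_1)$ and $\eta\in C_c^\infty(B_{1/2})$ with values in $[0,1]$, such that $\chi=1$ on $B_{1/2}$ and $\eta=1$ on $B_{1/4}$. Set
$$
\tilde u_i:=\chi\,(u_i-\bar u_i)=\varepsilon_i\chi v_i,\qquad f_i:=\nabla^m\big(\eta(v_i-v)\big).
$$
Then $|\tilde u_i|\leq C$, and
\begin{equation}\label{eq:fi}
f_i\rightharpoonup0\quad\text{and}\quad f_i-\eta\nabla^m(v_i-v)\to0\qquad\text{in }L^2.
\end{equation}
The maps $v_i$ are stationary. By the Leibniz rule, Lemma~\ref{lem:diffuse} and Remark~\ref{rem:diffuse}, the sequences $(\nabla^m(\chi v_i))$ and $(f_i)$ are diffuse. In view of \eqref{eq:fi}, strong convergence in $B_{1/4}$ will follow from
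\begin{equation}\label{eq:goal}
\int\eta\,\langle\nabla^mv_i,f_i\rangle\to0.
\end{equation}

\textbf{Step II. The normal part.}
We claim that
\begin{equation}\label{eq:intermediate}
\|\nabla^j\tilde u_i\|_{2m/j}^{m/j}=o(\varepsilon_i)\qquad\text{for }1\leq j\leq m-1.
\end{equation}
Take a $\gamma$-splitting $\nabla^m(\chi v_i)=h_i'+h_i''$, so that $\tilde u_i=\varepsilon_iJh_i'+\varepsilon_iJh_i''$. The first summand tends to $0$ in $\BMO$. Since $|\tilde u_i|\leq C$, the second has $\BMO$ norm at most $C$ for large $i$. Applying \eqref{eq:GN} to each summand, and recalling that $m/j>1$, we get
$$
\|\nabla^j\tilde u_i\|_{2m/j}^{m/j}\leq o(1)\,\varepsilon_i+C\gamma\,\varepsilon_i.
$$
As $\gamma$ is arbitrary, \eqref{eq:intermediate} holds. Together with \eqref{eq:normal} it gives
\begin{equation}\label{eq:normalsmall}
\|(I-T(u_i))\nabla^mv_i\|_{L^2(B_{1/2})}\to0.
\end{equation}
Since $\|\nabla^m\tilde u_i\|_2\leq C\varepsilon_i$, we also have
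\begin{equation}\label{eq:allsmall}
\|\nabla^j\tilde u_i\|_{2m/j}\to0\qquad\text{for }1\leq j\leq m.
\end{equation}

\textbf{Step III. The limit equation.}
Suppose that $\varphi_i$ has compact support in $B_{1/2}$ and that $\sum_{j=1}^m\|\nabla^j\varphi_i\|_{2m/j}$ is bounded. Dividing \eqref{eq:conservation} by $\varepsilon_i$ and using \eqref{eq:allsmall}, we find
\begin{equation}\label{eq:conslimit}
\int\langle\nabla^mv_i,\nabla^m\varphi_i\otimes A_lu_i\rangle\to0\qquad\text{for every }l.
\end{equation}
For a fixed smooth $\varphi$ this gives $\int\langle\nabla^mv,\nabla^m\varphi\otimes A_lp\rangle=0$, and so $\Delta^m(T(p)v)=0$ in $B_{1/2}$. Passing to the limit in $(I-T(u_i))\nabla v_i=0$ shows that $(I-T(p))v$ is constant. Hence $\Delta^mv=0$ in $B_{1/2}$.

\medskip
\textbf{Step IV. The tangential coefficients are almost gradients.}
Fix $l$ and let $g_i:=\langle Y_l(u_i),f_i\rangle$, a tensor of order $m$ with scalar entries. The sequence $(g_i)$ is diffuse. It converges weakly to $0$ in $L^2$, because $Y_l(u_i)\to Y_l(p)$ boundedly and almost everywhere. We claim that
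\begin{equation}\label{eq:almostgradient}
\|(I-\Pi)g_i\|_2\to0.
\end{equation}

Let $y_i:=Y_l(\bar u_i+\tilde u_i)-Y_l(\bar u_i)$. These maps have compact support and satisfy $|y_i|\leq C$. The chain rule gives $|\nabla^jy_i|\leq C\sum_{a=1}^j|\nabla^a\tilde u_i|^{j/a}$. Thus, by \eqref{eq:allsmall},
\begin{equation}\label{eq:yi}
\|\nabla^jy_i\|_{2m/j}\to0\qquad\text{for }1\leq j\leq m.
\end{equation}
Take a $\gamma$-splitting $f_i=f_i'+f_i''$. We have $f_i=\Pi f_i$, and $u_i=\bar u_i+\tilde u_i$ on the support of $f_i$. Therefore
$$
g_i=\langle Y_l(\bar u_i),f_i\rangle+\langle y_i,\nabla^mJf_i'\rangle+\langle y_i,\Pi f_i''\rangle.
$$
The operator $I-\Pi$ annihilates the first term, since $Y_l(\bar u_i)$ is constant. Its value on the second term tends to $0$ in $L^2$, by Lemma~\ref{lem:product}, Remark~\ref{rem:diffuse} and \eqref{eq:yi}. The third term has norm at most $C\gamma$ for large $i$. This proves \eqref{eq:almostgradient}.

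\medskip
\textbf{Step V. Testing the conservation law.}
Take a $\gamma$-splitting $g_i=g_i'+g_i''$ and let $\varphi_i:=\eta\,Jg_i'$. For large $i$ the functions $Jg_i'$ are bounded in $\dot H^m\cap\BMO$. By the John--Nirenberg inequality they are bounded in $L^{2m}(B_1)$, and by \eqref{eq:GN} their derivatives of order $j$ are bounded in $L^{2m/j}$ for $1\leq j\leq m$. Hence \eqref{eq:conslimit} applies to $\varphi_i$.

We compare $\nabla^m\varphi_i$ with $\eta g_i$. Substituting $g_i'=g_i-g_i''$, for large $i$ we get
\begin{align*}
\|\nabla^m\varphi_i-\eta g_i\|_2
&\leq\|\Pi g_i'-g_i\|_2+C\|Jg_i'\|_{W^{m-1,2}(B_1)}\\
&\leq\|(I-\Pi)g_i\|_2+C\|Jg_i\|_{W^{m-1,2}(B_1)}+C\gamma.
\end{align*}
The first term tends to $0$ by \eqref{eq:almostgradient}, and the second by the compactness of $J$. Since $|A_lu_i|\leq C$ and $\|\nabla^mv_i\|_{L^2(B_2)}\leq1$, we deduce from \eqref{eq:conslimit} that
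$$
\limsup_{i\to\infty}\Big|\int\eta\,\langle\nabla^mv_i,g_i\otimes A_lu_i\rangle\Big|\leq C\gamma.
$$
The left-hand side does not depend on $\gamma$, so it vanishes.

\medskip
\textbf{Step VI. Conclusion.}
Summing the last limit over $l$ and using \eqref{eq:frame}, we obtain $\int\eta\langle\nabla^mv_i,T(u_i)f_i\rangle\to0$. By \eqref{eq:normalsmall},
$$
\int\eta\,\langle\nabla^mv_i,(I-T(u_i))f_i\rangle=\int\eta\,\langle(I-T(u_i))\nabla^mv_i,f_i\rangle\to0.
$$
Adding the two limits gives \eqref{eq:goal}.
\end{proof}

\subsection{Stationarity implies partial regularity}

We write
$$\Theta(u;x,r):=\sum_{j=1}^mr^{2j-n}\int_{B(x,r)}|\nabla^ju|^2.$$

\begin{proposition}\label{prop:decay}
There are $\tau\in(0,1/8)$ and $\varepsilon_1>0$, depending only on $n$, $m$ and $\Tg$, with the following property. If $u\in W^{m,2}(B(x,r);\Tg)$ is stationary polyharmonic and $\Theta(u;x,r)\leq\varepsilon_1$, then
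$$\Theta(u;x,\tau r)\leq\tau\,\Theta(u;x,r).$$
\end{proposition}

\begin{proof}
By interior estimates for polyharmonic functions, every limit $v$ in Lemma~\ref{lem:compact} satisfies $|\nabla^jv|\leq C$ on $B_{1/4}$ for $1\leq j\leq m$. Hence $\Theta(v;0,2\tau)\leq C_1\tau^2$ for all $\tau<1/8$, with $C_1$ independent of the sequence. Fix $\tau$ so that $C_1\tau<2^{-n}$.

Suppose that no $\varepsilon_1$ works for this $\tau$. After translating and rescaling we obtain maps $u_i$ as in Lemma~\ref{lem:compact} whose normalizations satisfy
$$\Theta(v_i;0,2\tau)>\tau\,\Theta(v_i;0,2)\geq2^{-n}\tau.$$
Strong convergence gives $\Theta(v;0,2\tau)\geq2^{-n}\tau>C_1\tau^2$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\varepsilon_0:=2^{-n}\varepsilon_1$, with $\varepsilon_1$ as in Proposition~\ref{prop:decay}, and suppose that $\Theta(u;x,r)\leq\varepsilon_0$. Then $\Theta(u;y,r/2)\leq\varepsilon_1$ for every $y\in B(x,r/2)$. Iterating Proposition~\ref{prop:decay} gives
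$$
\rho^{2-n}\int_{B(y,\rho)}|\nabla u|^2\leq\Theta(u;y,\rho)\leq C\,\frac\rho r\qquad\text{for }0<\rho\leq r/2.
$$
By Morrey's lemma $u$ is locally H\"older continuous in $B(x,r/2)$. By Theorem~\ref{thm:GS} it is smooth there.

Let $\Sigma$ be the set of points of $\Omega$ with no neighbourhood on which $u$ is smooth. It is relatively closed, and every $x\in\Sigma$ satisfies $\Theta(u;x,r)>\varepsilon_0$ for all small $r$. The function $e:=\sum_{j=1}^m|\nabla^ju|^{2m/j}$ is locally integrable, and H\"older's inequality gives
$$
\Theta(u;x,r)\leq C\sum_{j=1}^m\Big(r^{-k}\int_{B(x,r)}e\Big)^{j/m}.
$$
Thus $\limsup_{r\to0}r^{-k}\int_{B(x,r)}e>0$ at every $x\in\Sigma$. For a locally integrable function and $k<n$, the set of such points is $\Haus^k$-null \cite[\S2.4.3]{EG}. Hence $\Haus^{n-2m}(\Sigma)=0$.
\end{proof}

\end{document}
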